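\documentclass[11pt]{amsart}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
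\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}

\title[Periods over Bounded Functions]{Transcendence of Periods over Bounded Holomorphic Functions and an Archimedean Parabolicity Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the algebraic relations among the periods of a family of varieties when the coefficients may be arbitrary bounded holomorphic functions on the universal cover of the base. Every transcendental period remains transcendental over these coefficients.

More precisely, for any admissible variation of integral mixed Hodge structures, we show that all the new relations come from a single equivariant map to a homogeneous space of the monodromy group. For a pure variation this space is a flag variety, and we give a criterion which identifies it. If the monodromy is arithmetic, the only new relations are those given by equivariant holomorphic maps to bounded symmetric domains. The mirror quintic shows that thin monodromy can produce others.
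\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Transcendence of period functions}

\subsubsection{The functional period conjecture}
Let $S$ be a smooth connected quasiprojective complex variety with function field $k$ and universal cover $\tS$. The periods $\int_\gamma\omega$ of a topologically locally trivial family of varieties over $S$ are meromorphic functions on $\tS$. Their transcendence degree over $k$ is the dimension of the algebraic monodromy group $\G$. By theorems of Nori and Ayoub \cite{Ayoub}, the relations among them are motivic. Bakker and Tsimerman \cite{BT} extended this to periods restricted to transcendental germs, proving the geometric Andr\'e--Grothendieck period conjecture.

\subsubsection{Transcendental coefficients}
In these results the coefficients of the relations are algebraic. A classical line of work allows them to be transcendental. Mahler \cite{Mahler} proved that $j,j',j''$ are algebraically independent over $\C(\tau,e^{2\pi i\tau})$, and Bertrand--Zudilin \cite{BZ1,BZ2} proved the corresponding statements for Siegel modular forms. Both are statements about periods, with coefficients built from the coordinates of a uniformization of $S$.

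This question makes sense for any family. By a theorem of Griffiths \cite{Griffiths}, after replacing $S$ by a Zariski open subset, $\tS$ is a bounded domain in $\C^n$. There is no preferred bounded realization, so it is natural to admit the coordinates of all of them at once.

\subsubsection{Functions of bounded type}
Let $\cB$ be the fraction field of the ring of \emph{all} bounded holomorphic functions on $\tS$. Its elements are said to be of \emph{bounded type}. If $\tS$ is the upper half-plane, $\cB$ is the meromorphic Nevanlinna class. It contains $\tau$ and $e^{2\pi i\tau}$, and its transcendence degree is uncountable. Our first result is that adjoining this field makes no transcendental period algebraic.

\begin{thm}[see \S\ref{secconseq}]\label{thmtrans}
A polynomial in the periods with coefficients in $k$ which is algebraic over $\cB k$ is algebraic over $k$.
\end{thm}

Algebraic independence is more delicate, since the ratio $\tau$ of two elliptic periods lies in $\cB$. More generally, call a simple factor of $\G^\ad_\R$ a \emph{Hermitian factor} of the family if there is a monodromy-equivariant holomorphic map from $\tS$ to a bounded symmetric domain of that factor. The coordinates of such a map are bounded. For arithmetic monodromy these account for all the relations.

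\begin{thm}[see Theorem \ref{thmarith}]\label{thmarithintro}
Suppose the family is smooth and projective, with arithmetic monodromy group. Let $D$ be the product of the domains of its Hermitian factors. Then
\[\trdeg_{\cB k}\cB k(\mathrm{periods})=\dim\G-\dim D.\]
\end{thm}

\subsection{Parabolicity}

\subsubsection{Motivation}
Both theorems follow from a description of the whole ideal of relations. It has a $p$-adic counterpart. Crew's parabolicity conjecture, proved by D'Addezio \cite{DAddezio}, says that passing from an overconvergent $F$-isocrystal with constant slopes to the underlying convergent one replaces the monodromy group by a parabolic subgroup. We find that adjoining $\cB$ has the same effect on a pure variation. The proofs are unrelated.

\subsubsection{Main result}
Let $\cV$ be an admissible variation of graded-polarizable integral mixed Hodge structures on $S$. We use the following notation:
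\begin{itemize}
\item $\pi$ is the fundamental group of $S$, $\rho$ is the monodromy representation, and $\Gamma=\rho(\pi)$;
\item $\G$ is the Zariski closure of $\Gamma$;
\item $\Omega\to S$ is the period torsor of \cite{BT}, and $\sigma:\tS\to\Omega^\an$ is the flat section whose coordinates are the periods;
\item $\cM$ is the field of meromorphic functions on $\tS$, and $\cP=\sigma^*\C(\Omega)\subset\cM$ is the field generated over $k$ by the periods.
\end{itemize}
A finite \'etale cover of $S$ changes neither $\tS$ nor $\cB$, so \emph{we assume throughout that $\G$ is connected}. A fixed point of an automorphism is \emph{attracting} if all eigenvalues of the derivative there have modulus less than one.

\begin{thm}\label{main}
There are an algebraic subgroup $\bH\subset\G_\C$ and a $\G_\C$-equivariant rational map $\varphi:\Omega\dashrightarrow Y:=\G_\C/\bH$ with the following properties.
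\begin{enumerate}
\item $\cP\cap\cB=(\varphi\circ\sigma)^*\C(Y)$, and $\cP$ and $\cB$ are linearly disjoint over this field.
\item $\trdeg_{\cB k}\cB\cP=\dim\bH$.
\item Some element of $\Gamma$ has an attracting fixed point on $Y$. In particular, if $\cV$ is pure then $\bH$ is parabolic.
\end{enumerate}
\end{thm}

Thus every new relation follows from the single fact that $\varphi\circ\sigma$ is of bounded type. In the pure case the next theorem determines $Y$. Recall that a group acting on a vector space is \emph{proximal} if one of its elements has a simple eigenvalue of strictly larger modulus than all the others.

\begin{thm}\label{criterion}
Suppose $\cV$ is pure. Let $W$ be an irreducible representation of $\G_\C$ and $X\subset\bP(W)$ the closed orbit. The following are equivalent.
\begin{enumerate}
\item There is a $\G_\C$-equivariant map $Y\to X$.
\item $\Gamma$ is proximal on $W$, and there is a $\rho$-equivariant holomorphic map $\tS\to X$ whose image misses a hyperplane of $\bP(W)$.
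\end{enumerate}
When they hold, the map in (2) is unique and is induced by $\varphi\circ\sigma$.
\end{thm}

Omitted hyperplanes of this kind appear in the work of Eskin--Kontsevich--M\"oller--Zorich \cite{EKMZ}, Daniel--Deroin \cite{DD} and Filip \cite{Filip}. There they govern equality in the lower bound for sums of Lyapunov exponents, and are linked to thinness. Theorem \ref{criterion} shows that the same condition governs transcendence.

The proofs use two known devices. One is to treat the relations as an equivariant point of a parameter space, as is done with Hilbert schemes in \cite{MPT,BT}. The other is to take boundary values of equivariant maps, as in the rigidity theory of Furstenberg and Margulis.

\begin{remark}\label{rmklimits}
Our results extend the functional Grothendieck conjecture to the coefficient field $\cB$. They fall short of the corresponding extension of the main theorem of \cite{BT}: we prove no inequality along transcendental subvarieties of $\tS$. Such a statement could not be local, since every holomorphic germ is bounded. Also, for mixed $\cV$ we determine $\bH$ exactly only when the graded variation acquires no new relations (Proposition \ref{propmixed}).
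\end{remark}

\subsection{Outline}
In \S\ref{secbackground} we recall the facts we need about periods, boundary values and proximal groups. In \S\ref{secproof} we prove Theorem \ref{main} and deduce Theorem \ref{thmtrans}. In \S\ref{secpar} we prove Theorem \ref{criterion} and use it to treat arithmetic monodromy. In \S\ref{secapp} we apply the results to abelian varieties, curves, hypersurfaces and the mirror quintic.

\section{Background Results}\label{secbackground}

\subsection{The period torsor}\label{sectorsor}
By \cite[\S2.3--2.4]{BT}, $\Omega\to S$ is an algebraic left $\G_\C$-torsor, the image of $\sigma$ is Zariski dense, and
\[\sigma(\gamma z)=\rho(\gamma)\sigma(z)\qquad(\gamma\in\pi).\]
Fix an affine open $S_0\subset S$ over which the algebraic bundle underlying $\cV$ is trivial, and put $R=\cO(\Omega|_{S_0})$. This ring is generated over $\cO(S_0)$ by the entries of the period matrix and the inverse of its determinant. It is a union of finite-dimensional representations of $\G_\C$, and we regard it as a subring of $\cP$.

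The connection is regular \cite{DeligneEq}, with quasi-unipotent local monodromy. So near a puncture of a curve mapping to $S_0$, with local coordinate $q=e^{2\pi i\tau}$, the periods are polynomials in $\tau$ whose coefficients are meromorphic germs in some $q^{1/N}$.

Let $\bU$ be the kernel of the action of $\G$ on the graded pieces of the weight filtration. It is unipotent. The quotient $\G/\bU$ is the algebraic monodromy group of $\gr\cV$, and is semisimple \cite[4.2.9]{DeligneHodge}; see also \cite{Andre}. In particular $\G_\C$ has no nontrivial characters. The period field of $\gr\cV$ is $\cP^{\bU}$.

\subsection{Boundary values}
Let $\Delta$ be the unit disc. We use two classical results.

\begin{thm}[Fatou, Riesz, Blaschke; see {\cite[Ch.~2, 11]{Duren}}]\label{fatou}
A function $f\neq0$ of bounded type on $\Delta$ has a finite nonzero nontangential limit $f^*(\xi)$ at almost every $\xi\in\partial\Delta$. The zeros $\tau_j$ of a nonzero function of bounded type on the upper half-plane satisfy
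\[\sum_j\frac{\operatorname{Im}\tau_j}{1+|\tau_j|^2}<\infty.\]
\end{thm}

\begin{thm}[see \cite{Nicholls}]\label{ergodic}
A lattice in $\operatorname{Aut}(\Delta)$ acts ergodically on $\partial\Delta$. Almost every $\xi\in\partial\Delta$ is conical: there are $\gamma_n$ in the lattice with $\gamma_n(0)\to\xi$ nontangentially.
\end{thm}

For such a sequence, the images of a compact subset of $\Delta$ stay within bounded hyperbolic distance of the radius to $\xi$. Hence $f\circ\gamma_n\to f^*(\xi)$ locally uniformly whenever $f^*(\xi)$ exists.

\subsection{Test curves}\label{sectest}
A \emph{test curve} is a smooth connected locally closed hyperbolic algebraic curve $C\subset S$ with $\pi_1(C)\to\pi$ surjective. Its uniformization lifts to a map $u:\Delta\to\tS$. This map is equivariant for the lattice $\pi_1(C)\subset\operatorname{Aut}(\Delta)$, and its image is the whole preimage of $C$.

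By the Lefschetz theorem \cite[II.1.2]{GMac}, a general one-dimensional linear section of $S$ becomes a test curve after any three points are removed. General sections are dense among all sections. We may therefore choose a test curve which is not contained in a given proper analytic subset of $\tS$, on which a given nonconstant meromorphic function is nonconstant, or which meets a given piece of smooth analytic hypersurface. We may also impose these conditions together.

\subsection{Proximal groups}\label{secprox}
Let $W$ be an irreducible representation of $\G_\C$. Since $\G$ is connected, $\Gamma$ is strongly irreducible on $W$ and on $W^\vee$. Let $\Lambda_W\subset\bP(W^\vee)$ be the set of $[\ell]$ such that some rank one operator $y\otimes\ell$ lies in the closure of $\Gamma$ in $\bP(\End W)$.

\begin{lemma}\label{limitset}
The set $\Lambda_W$ is compact and $\Gamma$-stable, and it is contained in every nonempty closed $\Gamma$-stable subset of $\bP(W^\vee)$. If it is nonempty, $\Gamma$ is proximal on $W$. If $\Gamma$ is arithmetic, $\Lambda_W$ is $\G(\R)$-stable.
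\end{lemma}

\begin{proof}
Compactness and stability are clear. Suppose $[g_n]\to[y\otimes\ell]$ with $g_n\in\Gamma$. A nonempty stable set spans $W^\vee$, so it contains some $[\ell']$ with $\ell'(y)\neq0$. Then $[\ell'\circ g_n]\to[\ell]$, which proves the containment.

Choose $h\in\Gamma$ with $\ell(hy)\neq0$. Then $[g_nh]$ tends to a rank one operator of nonzero trace, so $g_nh$ has a simple dominant eigenvalue for large $n$.

Left multiplication does not change the kernel of an operator, so $\Lambda_W$ is unchanged if $\Gamma$ is replaced by a commensurable group. If $\Gamma$ is arithmetic, $\Lambda_W$ is therefore stable under $\G(\Q)$, which is dense in $\G(\R)$.
\end{proof}

\begin{thm}[Guivarc'h]\label{guivarch}
Suppose $\Gamma$ is proximal on $W$. Then every nonempty closed $\Gamma$-stable subset of $\bP(W^\vee)$ carries a probability measure $\nu$ for which there is a constant $c$ with
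\[\int\log\frac{|\ell(v)|}{\|\ell\|}\,d\nu(\ell)\geq\log\|v\|-c\qquad\text{for all }v\neq0.\]
\end{thm}

\begin{proof}
The group $\Gamma$ is also proximal on $W^\vee$. Take for $\nu$ a measure on the given set which is stationary for the uniform measure on a finite symmetric generating set. By \cite[Theorem 14.1]{BQ} there is $t>0$ such that $\int(\|\ell\|\|v\|/|\ell(v)|)^t\,d\nu(\ell)$ is bounded independently of $v$. Now apply Jensen's inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

\subsection{Invariant functions}
The group $\pi$ acts on $\cM$ and preserves both $\cB$ and $\cP$.

\begin{lemma}\label{invB}
$\cB^\pi=\C$.
\end{lemma}

\begin{proof}
Suppose $f\in\cB^\pi$ is nonconstant. Choose a test curve on which $f$ is nonconstant and the denominator of $f$ does not vanish identically. The boundary values of $f\circ u$ are invariant under $\pi_1(C)$, so they are almost everywhere equal to a constant $a$ by Theorem \ref{ergodic}. Theorem \ref{fatou} gives $f\circ u-a=0$, a contradiction.
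\end{proof}

\begin{lemma}\label{invBP}
$(\cB\cP)^\pi=k$.
\end{lemma}

\begin{proof}
An invariant element $f$ is a meromorphic function on $S^\an$. Write
\[f=\frac{\sum b_ir_i}{\sum b'_jr'_j}\]
with $b_i,b'_j$ bounded and $r_i,r'_j\in R$. Choose a small open set of $\tS$ above $S_0$ on which the denominator has no zero, and which is a polydisc in coordinates $x_1,\dots,x_n\in k$. Each coordinate disc in it lies on an algebraic curve in $S_0$. We claim that $f$ is rational on the normalization $C$ of this curve.

Consider a puncture of $C$, with coordinate $q=e^{2\pi i\tau}$. On a half-plane $\operatorname{Im}\tau>c$ with $c$ large, the function $\tau$ and any given meromorphic germ in $q^{1/N}$ are of bounded type. By \S\ref{sectorsor} so are the $r_i$ and $r'_j$. The denominator of $f$ is not identically zero on the universal cover of $C$, so $f$ is of bounded type on this half-plane. It is also $1$-periodic.

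If $f$ were not meromorphic at $q=0$, then by Picard's theorem it would take some finite value $a$ along a sequence $q_j\to0$. Each $q_j$ gives a row $\tau_j+\Z$ of zeros of $f-a$. Translate the half-plane so that $c=0$. A row with $\operatorname{Im}\tau_j\geq1$ contributes at least a fixed positive amount to the sum in Theorem \ref{fatou}, so that sum diverges. This contradiction proves the claim.

Thus $f$ is algebraic in each $x_i$ separately, and hence algebraic over $k$ by \cite[Ch.~IX, \S5]{BM}. An algebraic function which is single-valued on $S^\an$ is rational.
\end{proof}

\begin{defn}
Let $X$ be a quasiprojective homogeneous $\G_\C$-variety. An \emph{equivariant map of bounded type} $\beta:\tS\dashrightarrow X$ is a meromorphic map with $\beta(\gamma z)=\rho(\gamma)\beta(z)$ and $\beta^*\C(X)\subset\cB$.
\end{defn}

Here $\beta$ is a meromorphic map to a projective closure of $X$, with image not contained in the boundary. Its image is Zariski dense by equivariance, so $\beta^*$ is defined.

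\begin{prop}\label{algebraic}
Every equivariant map of bounded type $\beta:\tS\dashrightarrow X$ has the form $\varphi\circ\sigma$ for a $\G_\C$-equivariant rational map $\varphi:\Omega\dashrightarrow X$.
\end{prop}

\begin{proof}
Let $T\subset X\times\Omega$ be the Zariski closure of the image of $(\beta,\sigma)$. It is irreducible and $\Gamma$-stable, hence $\G_\C$-stable, and it dominates $\Omega$. We have $\C(T)\subset\cB\cP$, so $\C(T)^{\G}=k$ by Lemma \ref{invBP}.

By Rosenlicht's theorem, invariant rational functions separate general orbits. So $T$ has a dense open stable subset whose fibers over $S$ are single orbits. Each of them maps isomorphically to a fiber of $\Omega$. Hence $T\to\Omega$ is birational, and $T$ is the graph of the required map.
\end{proof}

\subsection{The ideal of relations}
We now prove parts (1) and (2) of the theorem. Let
\[I=\ker(\cB\otimes_\C R\to\cM).\]
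The ring $\cB\otimes_\C R$ is noetherian, so there is a finite-dimensional $\G_\C$-stable subspace $E\subset R$ such that $I_E:=I\cap(\cB\otimes E)$ generates $I$. The subspace $I_E$ is a $\cB$-point of a Grassmannian of $E$. It therefore defines a meromorphic map $\beta$ from $\tS$ to that Grassmannian, with Pl\"ucker coordinates in $\cB$.

This map is equivariant. Indeed, if $\sum b_i(z)r_i(\sigma(z))=0$, then substituting $\gamma z$ for $z$ gives
\[\sum b_i(\gamma z)\,(\rho(\gamma)^{-1}r_i)(\sigma(z))=0,\]
where $(gr)(w)=r(g^{-1}w)$. This is again an element of $I_E$, so $\rho(\gamma)^{-1}\beta(\gamma z)=\beta(z)$.

The Zariski closure of the image of $\beta$ is thus an irreducible $\G_\C$-variety whose function field embeds in $\cB$. By Lemma \ref{invB} it has no nonconstant invariant rational functions, so it has an open orbit $Y=\G_\C/\bH$. By Proposition \ref{algebraic} we have $\beta=\varphi\circ\sigma$ for an equivariant rational map $\varphi$. Hence
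\[F:=\beta^*\C(Y)\subset\cP\cap\cB.\]

By construction $I_E$ is defined over $F$, so $I$ is generated by $I\cap(F\otimes R)$. This says that
\[\cB\otimes_FF[R]=(\cB\otimes_\C R)/I\longrightarrow\cM\]
is injective. The fraction field of $F[R]$ is $\cP$. Therefore $\cP$ and $\cB$ are linearly disjoint over $F$, and in particular $F=\cP\cap\cB$. This proves (1).

It follows that
\[\trdeg_\cB\cB\cP=\dim\Omega-\dim Y=\dim S+\dim\bH.\]
The same formula for the trivial variation gives $\trdeg_\cB\cB k=\dim S$, and (2) follows.

\subsection{Contraction}
Part (3) comes from the existence of boundary values.

\begin{prop}\label{contraction}
Let $W$ be a representation of $\G_\C$ and $X\subset\bP(W)$ an orbit which spans $W$. Let $\beta=[b]:\tS\dashrightarrow X$ be an equivariant map of bounded type, with $b:\tS\to W$ bounded and holomorphic. Choose a test curve whose preimage contains a point where $b\neq0$ and $[b]\in X$. Then there are $g_n\in\Gamma$, $[y]\in X$ and $0\neq\ell\in W^\vee$ such that
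\begin{enumerate}
\item the maps $g_n\cdot(\beta\circ u):\Delta\to\bP(W)$ converge locally uniformly to $[y]$;
\item $g_n/\|g_n\|\to y\otimes\ell$ in $\End W$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a homogeneous polynomial $P$ of positive degree which vanishes on $\overline X\setminus X$ and for which $P\circ b\circ u\neq0$. By Theorems \ref{fatou} and \ref{ergodic} there is a conical point $\xi$ at which $b\circ u$ has a nontangential limit $y$ with $P(y)\neq0$. Thus $[y]\in X$.

Let $\gamma_n(0)\to\xi$ nontangentially with $\gamma_n\in\pi_1(C)$, and let $g_n$ be the image of $\gamma_n$ in $\Gamma$. Then $g_n\cdot(\beta\circ u)=\beta\circ u\circ\gamma_n$, which gives (1).

After passing to a subsequence, $g_n/\|g_n\|$ converges to some $e\neq0$. By (1), $e$ sends each vector $b(u(z))$ into $\C y$. These vectors span a $\Gamma$-stable subspace which meets the cone over $X$, so they span $W$. This gives (2).
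\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Apply the proposition to $Y$, with $W$ the span of its Pl\"ucker image. The maps $g_n$ converge to the constant $[y]$ locally uniformly on $\{\ell\neq0\}$. Choose $h\in\Gamma$ with $\ell(hy)\neq0$. Then $g_nh\to[y]$ uniformly on a coordinate ball around $[y]$ in $Y$. By the Cauchy estimates, $g:=g_nh$ is a contraction of a smaller ball for large $n$. So $g$ has an attracting fixed point.

Conjugating $\bH$, we may assume that it is the stabilizer of this point. Then all eigenvalues of $\Ad(g)$ on $\fg/\fh$ have modulus less than one. So $\fh$ contains every generalized eigenspace of $\Ad(g)$ whose eigenvalue has modulus at least one.

If $\cV$ is pure then $\G$ is semisimple. Choose a maximal torus containing the semisimple part $g_s$ of $g$. Then $\fh$ contains the Lie algebra of this torus and all the root spaces with $|\alpha(g_s)|\geq1$. These form a parabolic subalgebra, so $\bH$ is parabolic.
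\end{proof}

\subsection{First consequences}\label{secconseq}
We prove Theorem \ref{thmtrans} for an arbitrary admissible $\cV$.

\begin{proof}[Proof of Theorem \ref{thmtrans}]
We first show that $\cO(\G_\C/\bH^0)=\C$, where $\bH^0$ is the identity component. A power $g'$ of the element $g$ above lies in $\bH^0$, and the base point of $\G_\C/\bH^0$ is an attracting fixed point of $g'$. Let $\mathfrak m$ be the maximal ideal there. Let $E\supset\C$ be a finite-dimensional stable space of regular functions. Then $E/\C\cong E\cap\mathfrak m$ embeds in $\mathfrak m/\mathfrak m^N$ for large $N$. So every eigenvalue of pullback by $g'$ on $E/\C$ has modulus less than one. But the determinant of $E/\C$ is a character of $\G_\C$, and is therefore trivial. Hence $E=\C$.

Now let $r\in k[R]$ be algebraic over $\cB k$. By Theorem \ref{main}(1), $\cP$ and $\cB k$ are linearly disjoint over $Fk$, so $r$ is algebraic over $Fk$. For general $s\in S$, the regular function $r|_{\Omega_s}$ is therefore locally constant on the fibers of $\varphi:\Omega_s\to Y$. So it comes from $\G_\C/\bH^0$ and is constant. Hence $r\in k$.
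\end{proof}

The next result shows that extensions cannot create new relations on their own.

\begin{prop}\label{propmixed}
If the space $Y$ attached to $\gr\cV$ is a point, then so is the one attached to $\cV$. In that case $\cP$ and $\cB$ are linearly disjoint over $\C$.
\end{prop}

\begin{proof}
We have $\C(Y)^{\bU}\subset\cP^{\bU}\cap\cB=\C$. Since $\bU$ is normal, it follows that $\bU_\C$ acts transitively on $Y$. As $\bU$ is unipotent, $Y$ has a $\bU_\C$-invariant volume form, unique up to a scalar. The group $\G_\C$ multiplies this form by a character, and so preserves it. This is incompatible with an attracting fixed point unless $Y$ is a point.
\end{proof}

\section{Determining the parabolic}\label{secpar}

Throughout this section $\cV$ is pure, so that $Y$ is a flag variety.

\subsection{Omitted hyperplanes}
Let $X\subset\bP(W)$ be the closed orbit of an irreducible representation.

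\begin{prop}\label{omit}
Let $\beta:\tS\dashrightarrow X$ be an equivariant map of bounded type. Then $\Lambda_W$ is nonempty, $\beta$ is holomorphic, and its image misses every hyperplane in $\Lambda_W$.
\end{prop}

\begin{proof}
First take any test curve as in Proposition \ref{contraction}, and write $\beta\circ u=[v]$ with $v:\Delta\to W\setminus\{0\}$ holomorphic. Let
\[\Lambda'=\{[\ell']\in\bP(W^\vee)\mid \ell'\circ v\text{ has no zero}\}.\]
This set is $\Gamma$-stable. Since $v(\Delta)$ spans $W$, it is closed by Hurwitz's theorem.

Take $g_n,y,\ell$ from Proposition \ref{contraction}, so that $[\ell]\in\Lambda_W$, and choose $\ell_0$ with $\ell_0(y)=1$. By part (1) of that proposition, $\ell_0(g_nv)$ has no zero on a given compact set when $n$ is large. By part (2), $\ell_0(g_nv)/\|g_n\|\to\ell\circ v$. Hurwitz's theorem gives $[\ell]\in\Lambda'$. Thus $\Lambda'$ is nonempty, and $\Lambda_W\subset\Lambda'$ by Lemma \ref{limitset}.

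Now write $\beta=[w]$ locally on $\tS$, where $w$ is holomorphic and vanishes only in codimension at least two. Let $[\ell']\in\Lambda_W$. If $\ell'\circ w$ had a zero, it would vanish on a piece of smooth hypersurface on which $w\neq0$. By \S\ref{sectest} we could choose the test curve to meet this piece, contradicting $\Lambda_W\subset\Lambda'$. So $\ell'\circ w$ has no zero, and in particular neither does $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (1). The composite $\tS\dashrightarrow Y\to X$ is an equivariant map of bounded type, and (2) follows from Proposition \ref{omit} and Lemma \ref{limitset}.

Assume (2), and let $\beta$ be the given map. The hyperplanes it misses form a nonempty $\Gamma$-stable set, which is closed by Hurwitz's theorem. Let $\nu$ be a measure on this set as in Theorem \ref{guivarch}. For a local holomorphic lift $w$ of $\beta$ to $W\setminus\{0\}$, the function
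\[h_w(z)=\int\log\frac{|\ell(w(z))|}{\|\ell\|}\,d\nu(\ell)\]
is pluriharmonic. After multiplying $w$ by a unit we may assume that $h_w=0$. Two lifts normalized in this way differ locally by a constant of modulus one. Since $\tS$ is simply connected, there is a global lift with $h_w=0$. By Theorem \ref{guivarch} it satisfies $\log\|w\|\leq c$.

Thus $\beta$ is of bounded type. By Proposition \ref{algebraic}, $\beta^*\C(X)\subset\cP\cap\cB$. This inclusion gives an equivariant rational map $Y\dashrightarrow X$ through which $\beta$ factors, and the map is regular by homogeneity. This proves (1). Uniqueness follows because there is at most one equivariant map between two flag varieties of $\G_\C$.
\end{proof}

\subsection{Arithmetic monodromy}
We view a bounded symmetric domain $D_i$ of a simple factor of $\G^\ad_\R$ as an open orbit in its compact dual $\check D_i$. The Harish-Chandra coordinates are bounded on $D_i$ and generate $\C(\check D_i)$. See \cite{Mok} for these facts and for the properties of the Bergman kernel used below.

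\begin{thm}\label{thmarith}
Suppose $\Gamma$ is arithmetic, that is, commensurable with $\G(\Z)$. Each Hermitian factor has a unique equivariant holomorphic map $\tS\to D_i\subset\check D_i$, and
\[Y=\prod_i\check D_i,\]
the product being over the Hermitian factors. Thus $\cP\cap\cB$ is generated by the coordinates of these maps, and
\[\trdeg_{\cB k}\cB\cP=\dim\G-\sum_i\dim D_i.\]
\end{thm}

\begin{proof}
An equivariant holomorphic map $\tS\to D_i$ is of bounded type. As in the previous proof, it is induced by the unique equivariant map $Y\to\check D_i$.

Conversely, let $X$ be a quotient of $Y$ corresponding to a maximal parabolic subgroup. Embed it as the closed orbit of an irreducible representation $W$, and let $\beta:\tS\to X$ be the induced map. By Proposition \ref{omit}, the image of $\beta$ lies in
\[\cD=\{x\in X\mid \ell(x)\neq0\text{ for all }[\ell]\in\Lambda_W\}.\]
By Lemma \ref{limitset} this set is open and $\G(\R)$-stable. It lies in an affine chart of $\bP(W)$, since $\Lambda_W$ is nonempty.

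The group $\G_\R$ acts on $X$ through a single simple factor of $\G_\R^\ad$. Let $L$ be the identity component of the real points of that factor. If $L$ were a complex group it would act transitively on $X$, which is impossible as $\cD\neq X$. So $L$ is a real form of the complex simple group acting on $X$.

\begin{claim}
Every $L$-orbit in $\cD$ is a bounded symmetric domain with compact dual $X$.
\end{claim}

\begin{proof}
Let $x=[v]\in\cD$. We first show that the stabilizer $L_x$ is compact. By compactness of $\Lambda_W$ there is $c>0$ with $\|\ell\|\leq c|\ell(v)|$ for all $[\ell]\in\Lambda_W$. Represent each element of $L_x$ by the operator $g$ on $W$ with $gv=v$. Since $\Lambda_W$ is $L$-stable,
\[\|\ell\circ g\|\leq c|\ell(gv)|=c|\ell(v)|\qquad([\ell]\in\Lambda_W).\]
As $\Lambda_W$ spans $W^\vee$, these operators form a bounded group. So $L_x$ is compact.

The rest is the standard analysis of real orbits on a flag variety \cite{Wolf}. Let $\fq$ be the parabolic subalgebra of $(\operatorname{Lie}L)_\C$ fixing $x$. The complexified Lie algebra of $L_x$ is $\fq\cap\bar\fq$. An intersection of two parabolic subalgebras has full rank, so $L_x$ contains a compact Cartan subgroup. Complex conjugation sends each of its roots to the negative. Hence $\fq+\bar\fq=(\operatorname{Lie}L)_\C$, and the orbit $Lx$ is open.

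Let $K\supset L_x$ be a maximal compact subgroup. The subalgebra $\fq\cap\fk_\C$ contains at least one root space from each opposite pair in $\fk_\C$, so it is parabolic. Therefore $Kx$ is a connected compact complex submanifold. It lies in an affine chart, so it is a point, and $L_x=K$. Thus $Lx$ is the symmetric space $L/K$ with an invariant complex structure, and its inclusion in $X$ is the Borel embedding.
\end{proof}

The orbits in $\cD$ are open and $\tS$ is connected, so the image of $\beta$ lies in one of them. Thus $L$ is a Hermitian factor and $X$ is a compact dual of it.

It remains to show that a given factor $L$ contributes only one maximal parabolic. The space $L/K$ has exactly two invariant complex structures, and they are conjugate. Each determines the corresponding parabolic. So if there were two parabolics, we would have a holomorphic map $f$ and an antiholomorphic map $f'$ from $\tS$ to $D=L/K$, both equivariant and nonconstant.

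Let $\kappa$ be the Bergman kernel of $D$, which has no zeros on $D\times D$. The function
\[\delta(z,w)=\log\frac{\kappa(z,z)\kappa(w,w)}{|\kappa(z,w)|^2}\]
is invariant under automorphisms of $D$. It is at most a constant times the distance from $z$ to $w$. Indeed, we may move the pair into a maximal polydisc, where $\delta$ is a multiple of $\sum_j\log\cosh r_j$ and the $r_j$ are proportional to the distances in the factors.

Hence $\delta(f,f')$ descends to a test curve $C$. Since $\kappa(f,f')$ is holomorphic and $f$ is nonconstant on $C$ by equivariance, this function is subharmonic and not harmonic. By the Schwarz lemma, $f$ and $f'$ are Lipschitz for the hyperbolic metric of $C$. So $\delta(f,f')=O(\log\log(1/|q|))$ at each puncture. It therefore extends to a subharmonic function on the compactification of $C$, and is constant. This is a contradiction.

A parabolic subgroup is the intersection of the maximal parabolic subgroups containing it, so $Y=\prod_i\check D_i$. The remaining statements follow from Theorem \ref{main}.
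\end{proof}

\section{Applications}\label{secapp}

\subsection{Abelian varieties and curves}
Let $S$ be the moduli space of principally polarized abelian varieties of dimension $g$, or of curves of genus $g\geq2$, with level $3$ structure. Then $\tS$ is Siegel space or Teichm\"uller space. Let $\cV$ be the first cohomology of the universal family, and $\tau$ its normalized period matrix.

\begin{thm}\label{thmsiegel}
A rational function in the periods and the algebraic moduli is of bounded type if and only if it lies in $\C(\tau)$. Moreover
\[\trdeg_{\cB k}\cB\cP=\frac{g(3g+1)}{2}.\]
\end{thm}

\begin{proof}
The monodromy group has finite index in $\mathrm{Sp}_{2g}(\Z)$, and $\tau$ is an equivariant holomorphic map to Siegel space. By Theorem \ref{thmarith} the transcendence degree is $g(2g+1)-g(g+1)/2$.
\end{proof}

The field $\cB$ contains the functions $e^{2\pi i\tau_{ij}}$, which appear as coefficients in \cite{BZ2}. For curves it also contains the coordinates of every Bers embedding. For $g=1$, the field $\cP$ has the same algebraic closure as $\C(\tau,j,j',j'')$, and we obtain the following strengthening of Mahler's theorem.

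\begin{cor}
The functions $j,j',j''$ satisfy no nonzero polynomial equation whose coefficients are bounded holomorphic functions on the upper half-plane.
\end{cor}

\subsection{Hypersurfaces}
Let $S$ be any nonempty Zariski open subset of the space of smooth hypersurfaces of a given degree and even dimension. Pass to a finite \'etale cover so that $\G$ is connected, and let $\cV$ be the primitive middle cohomology. Assume that the intersection form has signature $(p,q)$ with $p,q\geq3$. This holds, for example, for surfaces of degree at least $5$.

\begin{thm}
The fields $\cP$ and $\cB$ are linearly disjoint over $\C$. The same holds for any admissible variation on $S$ whose graded pieces are constant or are direct summands of tensor constructions on $\cV$.
\end{thm}

\begin{proof}
By Beauville \cite{Beauville}, $\Gamma$ is an arithmetic subgroup of $\mathrm{SO}(p,q)$, and this is unaffected by shrinking $S$. The adjoint group is simple and is not of Hermitian type, so $Y$ is a point by Theorem \ref{thmarith}. The second statement follows from Proposition \ref{propmixed}.
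\end{proof}

In particular, shrink $S$ as in \cite{Griffiths} so that $\tS$ is a bounded domain. Then adjoining the coordinates of any number of bounded realizations creates no new relation among the periods.

\subsection{The mirror quintic}
Finally we show that arithmeticity cannot be dropped from Theorem \ref{thmarith}. Let $\cV$ be the weight three variation of the mirror quintic family over $S=\bP^1\setminus\{0,1,\infty\}$. Its Hodge numbers are $(1,1,1,1)$, and $\G=\mathrm{Sp}_4$ by \cite{BH}. Its monodromy is thin \cite{BravThomas}.

The Hodge plane $F^2$ defines an equivariant holomorphic map from $\tS$ to the Lagrangian Grassmannian $X\subset\bP^4$. Proving a conjecture of \cite{EKMZ}, Filip \cite{Filip} showed that there is a flat Lagrangian plane which is transverse to $F^2$ at every point of $\tS$.

\begin{prop}
The ratios of the Pl\"ucker coordinates of $F^2$ are of bounded type, and
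\[\trdeg_{\cB k}\cB\cP\leq7<10=\dim\G.\]
However, $\cV$ has no Hermitian factor.
\end{prop}

\begin{proof}
By Filip's theorem, the map $F^2$ misses a hyperplane. Since $\Gamma$ is Zariski dense in the split group $\mathrm{Sp}_4(\R)$, it is proximal on the five-dimensional representation \cite{GM}. By Theorem \ref{criterion}, $F^2$ is induced by a map $Y\to X$. As $\dim X=3$, the first two statements follow from Theorem \ref{main}.

An equivariant holomorphic map to a Siegel domain in $X$ would be of bounded type, so it would be induced by the same map $Y\to X$. It would therefore equal $F^2$. This is impossible, because the Hermitian form given by the polarization has signature $(1,1)$ on $F^2$.
\end{proof}

\end{document}
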